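\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\mc}{\mathcal}
\newcommand{\wh}{\widehat}

\title[Growth of Poincar\'e series]{Growth of Poincar\'e series and of the resolvent\\ on geometrically finite hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For geometrically finite hyperbolic manifolds $\Gamma\backslash\hh^{n+1}$ with $n$ large and critical exponent close to $n$, we bound the continued Poincar\'e series and the resolvent kernel on vertical lines. In finite volume we obtain $P_{\sigma+it}=O(|t|^{n-\sigma-1/2+\eps})$ in a strip of width proportional to $n$. This gains $|t|^{1/2}$ over spectral theory, and the exponent is optimal. We also deduce the optimal exponent for the number of pairs at a given distance in a well-distributed subset of $\rr^n$, for $n$ large.
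\end{abstract}
\maketitle

\section{Introduction}
Let $X=\Gamma\backslash\hh^{n+1}$ be a geometrically finite hyperbolic manifold and let $\delta$ be the critical exponent of $\Gamma$. The distribution of the orbits of $\Gamma$ is encoded in the Poincar\'e series
\[P_s(m,m')=\sum_{\gamma\in\Gamma}e^{-sd(m,\gamma m')},\qquad {\rm Re}(s)>\delta,\]
which is closely tied to the resolvent $R_X(s)=(\Delta_X-s(n-s))^{-1}$. Lax and Phillips \cite{LP} described the spectrum of $\Delta_X$ and used it to count orbit points when $\delta>n/2$. The resolvent was continued meromorphically by Mazzeo and Melrose \cite{MM} and by Guillop\'e and Zworski \cite{GZ} in the absence of cusps. Guillarmou and Mazzeo \cite{GM} then continued both $R_X(s)$ and $P_s$ to the whole plane for all geometrically finite groups.

Once a Dirichlet series has been continued, the next question is its size. This is measured by the Lindel\"of function
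\[\mu(\sigma)=\inf\{\mu\geq0;\ P_{\sigma+it}(m,m')=O(|t|^{\mu})\text{ for }|t|\geq1\}.\]
Spectral theory and the local Weyl law give $\mu(\sigma)\leq n/2$ for $\sigma>n/2$. By convexity it follows that
\begin{equation}\label{convexity}
\mu(\sigma)\leq (\delta-\sigma)\,\frac{n}{2\delta-n},\qquad n/2<\sigma\leq\delta .
\end{equation}
In finite volume, where $\delta=n$, this reads $\mu(\sigma)\leq n-\sigma$. The same spectral input underlies the remainder estimate of \cite{LP}. Dolgopyat's method \cite{Na,St,LiP} gives high frequency information in a thin strip to the left of $\delta$, and the fractal uncertainty principle \cite{BDy} does so near ${\rm Re}(s)=n/2$. For arithmetic groups one can also use the circle method. But non-arithmetic lattices exist in every dimension \cite{GPS}, and as far as we know the optimal bound for $\mu(\sigma)$ over all lattices has not been determined for any $\sigma\in(n/2,n)$.

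We determine it on an interval of length proportional to $n$, when $n$ is large.

\begin{theo}\label{th1}
There are absolute constants $C_0$ and $n_0$ with the following property. Let $X=\Gamma\backslash\hh^{n+1}$ be geometrically finite, with $n\geq n_0$ and $n-\delta\leq n/800$. Then for all $m,m'\in\hh^{n+1}$ and all $\sigma$ with $C_0\leq\delta-\sigma\leq n/800$,
\[\mu(\sigma)\leq \delta-\sigma-\frac12+401\,(\delta-\sigma)\frac{n-\delta}{n}.\]
In particular, if $X$ has finite volume, then $P_{\sigma+it}(m,m')=O(|t|^{n-\sigma-\frac12+\eps})$ for $|t|\geq 1$ and every $\eps>0$.
\end{theo}

No hypothesis is made on the base points, on the cusps or on the arithmetic nature of $\Gamma$. The gain of $1/2$ cannot be increased.

\begin{prop}\label{sharp}
Let $\Gamma\subset{\rm SO}_0(n+1,1;\zz)$ be torsion-free and geometrically finite, and let $m=m'=(1,0,\dots,0)$ in the hyperboloid model. Then $\mu(\sigma)\geq\delta-\sigma-\frac12$ for $n/2<\sigma<\delta$.
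\end{prop}

Thus, among all lattices, the arithmetic ones have the fastest growing Poincar\'e series in the range of Theorem \ref{th1}. In infinite volume the theorem improves on \eqref{convexity} whenever $(\delta-\sigma)(n-\delta)\leq n/802$.

The result has limitations. The constants $C_0$ and $n_0$ are effective but large, and we have not computed them. We do not reach the critical line. Nor do we improve the remainder in the lattice point problem, which would require cancellation between different values of $t$.

\subsection{An outline of the proof}
The main contribution to $P_{\sigma+it}$ comes from the $\gamma$ with $e^{d(m,\gamma m')}$ close to $|t|$. We cut the geodesic from $m$ to $\gamma m'$ at its midpoint. Seen from there, its ends are vectors $p,q\in\rr^{n+2}$ of size $A\approx|t|^{1/2}$, and $\cosh d$ is a bilinear function $p\cdot q$. The vectors $p$ lie within $1/A$ of the light cone and their directions are $1/A$-separated, and the same holds for the $q$. Nothing else about them is used.

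The function $(p\cdot q)^{-it}$ is $|t|^{-1/2}$ times a superposition of about $A^2$ additive characters $e^{2\pi i\alpha p\cdot q}$. We have to show that all of these together contribute hardly more than one of them can. When $p$ and $q$ are integer vectors this is the familiar statement that the major arcs dominate. In general we must first find the lattices.

Cone decoupling \cite{BD} shows that sums of two vectors $p$ are at least as spread out as the points of $\zz^{n+2}$. By duality, a character can therefore contribute only on subsets which behave like pieces of a lattice, and the Balog--Szemer\'edi--Gowers theorem extracts these subsets. Two such pieces interact at very few frequencies $\alpha$, because a lattice in high dimension is commensurable with very few of its dilates. This step is modelled on the multiplicative inequality of Bentkus and G\"otze \cite{BG}, which separates the large values of a quadratic Weyl sum.

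It may still happen that there are many small pieces, lying in different dilates of one lattice, so that every frequency contributes a little. The key observation is that the problem is unchanged if each vector is multiplied by its own scalar. We use this freedom to move the pieces into a common lattice. Only a few frequencies then remain, and each of them is estimated directly.

\subsection{Applications}
The first consequence is a bound for the Schwartz kernel of the resolvent.

\begin{cor}\label{cor1}
Under the hypotheses of Theorem \ref{th1}, if $m\notin\Gamma m'$, then for $|t|\geq1$ and $\eps>0$,
\[R_X(\sigma+it;m,m')=O\big(|t|^{\frac n2+\delta-\sigma-\frac32+401(\delta-\sigma)\frac{n-\delta}n+\eps}\big).\]
\end{cor}

Our main estimate, Theorem \ref{bilinear}, involves no group, and so it also applies in Euclidean geometry.

\begin{cor}\label{cor2}
Let $n\geq n_0$ and let $E\subset\rr^n$ be a $1$-separated subset of a ball of radius $A\geq2$. Then for all $r>0$ and $\eps>0$,
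\[\sharp\{(x,y)\in E\times E;\ \big||x-y|^2-r^2\big|\leq1\}\leq C_{n,\eps}A^{2n-2+\eps}.\]
\end{cor}

A well-distributed set of $N\asymp A^n$ points therefore has $O(N^{2-2/n+\eps})$ pairs at any one distance. The integer lattice shows that the exponent $2-2/n$ is optimal. The exponent which follows from Falconer's estimate \cite{Fa} is $2-2/(n+1)$; see \cite{IS,Io} for this problem and its history. The recent solution of Falconer's distance conjecture \cite{OA} concerns the size of the set of all distances, and is not used here.

\subsection{Organization of the paper}
In \S2 we state the bilinear estimate and derive the consequences of decoupling that we need. The pieces of lattices are studied in \S3, and the bilinear estimate is proved in \S4. We return to hyperbolic manifolds in \S5 and prove Corollary \ref{cor2} in \S6. The results quoted from harmonic analysis and additive combinatorics are stated in the appendix.

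\section{Separated sets near the light cone}
We write $e(x)=e^{2\pi ix}$ and $\wh\nu(\xi)=\int e(x\cdot\xi)\,d\nu(x)$. The letter $C$ denotes an absolute constant, which may change from line to line but \emph{does not depend on $n$}. The constants in $O(\cdot)$ and $\asymp$ may depend on $n$ and on other fixed data, such as cutoff functions. There is a large parameter $A\geq2$, and $F\lesssim G$ means that $F=O(A^\eps G)$ for every $\eps>0$. For $Y\subset\rr^{n+2}$ we write $|Y|$ for its Lebesgue measure, $kY=Y+\dots+Y$ for its $k$-fold sumset, and $u\cdot Y$ for its dilate by $u$.

A finite family $V$ of vectors in $\rr^{n+2}$ is called \emph{admissible} if, after a linear change of coordinates with bounded norm and bounded inverse, its members $p=(p_0,p')$ satisfy
\[p_0\asymp A,\qquad p_0-|p'|=O(1/A),\]
and each ball of radius $1/A$ in $S^n$ contains $O(1)$ of the directions $p'/|p'|$. A ball of radius $r\geq1$ then contains $O(r^n)$ members of $V$. We put
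\[\mu_V=A^{-n}\sum_{p\in V}\delta_p,\qquad \|V\|=A^{-n}\,\sharp V=O(1).\]
A \emph{weight} on $V$ is a function $a$ with $|a|\leq 1$. A \emph{rescaling} is a positive function $\rho\asymp1$ on $V$, and $\rho V$ is the family of the vectors $\rho(p)p$. Subfamilies and rescalings of admissible families are admissible.

\begin{theo}\label{bilinear}
There are absolute constants $C_0\geq 1$ and $n_0$ such that the following holds for $n\geq n_0$. Let $V,W$ be nonempty admissible families with weights $a,b$, and put $\tau=\|V\|\,\|W\|$. Let $\psi\in C_0^\infty((0,\infty))$, $t\in\rr$, $A^{-4/3}\leq\la\leq A^2$ and $L=\max(\la,1/\la)$. Then
\begin{equation}\label{form}
\mc T:=A^2\iint a(p)b(q)\Big(\int_0^\infty\psi(\alpha/\la)\,\alpha^{it}e(\alpha\, p\cdot q)\,d\alpha\Big)d\mu_V(p)\,d\mu_W(q)
\end{equation}
satisfies
\[|\mc T|\lesssim L^{C_0}\,\tau^{-C_0/n}\min(\tau,\la^{n/100}),\]
uniformly in $t$, in $\la$, and for $\psi$ in a bounded subset of $C_0^\infty((0,\infty))$.
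\end{theo}

\subsection{Fourth moments}
Fix a Schwartz function $\phi\geq0$ with $\phi\geq1$ on the unit ball and with $\wh\phi$ supported in that ball. Using translates and dilates of $\phi$ as majorants, we obtain two inequalities for a finite positive measure $\nu$ and a complex measure $\nu'$ with $|\nu'|\leq\nu$:
\begin{align}
\nu(B(x,r))&\leq O(r^{n+2})\int_{|\xi|\leq1/r}|\wh\nu|\,d\xi,\label{maj1}\\
\int_{B(\xi_0,R)}|\wh{\nu'}|^2d\xi&\leq O(R^{n+2})\,(\nu\otimes\nu)\{|x-x'|\leq1/R\}.\label{maj2}
\end{align}
For $1/A\leq R\leq A$ define
\[\Phi(R)=A^{-n}R^2\quad\text{if }R<1,\qquad \Phi(R)=(R/A)^{n+1}\quad\text{if }R\geq1 .\]

\begin{lem}\label{moments}
Let $V$ be admissible, $a$ a weight, $F=\wh{a\mu_V}$ and $1/A\leq R\leq A$. Then $\int_{B(\xi_0,R)}|F|^4\lesssim\Phi(R)$ for all $\xi_0$. Moreover, if $(B_k)$ are boundedly overlapping balls of radius $1/A$ in $B(0,O(R))$, then
\begin{equation}\label{sups}
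\sum_k\sup_{B_k}|F|^4\lesssim A^{n+2}\Phi(R).
\end{equation}
\end{lem}
\begin{proof}
A translation in $\xi$ only changes the weight, so we take $\xi_0=0$. Suppose that $R<1$. For given $p_2,p_3,p_4$, the set of $p_1$ with $|p_1+p_2-p_3-p_4|\leq1/R$ has mass $O((RA)^{-n})$. The first bound now follows from \eqref{maj2}.

Suppose that $R\geq1$, and let $f(\xi)=\phi(\xi/R)\sum_pa(p)e(p\cdot\xi)$. After dilation by $1/A$, the frequencies of $f$ lie in a neighbourhood of a truncated cone of width $\eta\asymp(AR)^{-1}$. Group the points of $V$ by direction into $O((AR)^{n/2})$ sectors of aperture $\eta^{1/2}$, and write $f=\sum f_\theta$ accordingly. A sector contains $O(M)$ points, where $M=(A/R)^{n/2}$. The balls $B(p,1/R)$ have bounded overlap, so
\[\|f_\theta\|_4^4\leq\|f_\theta\|_\infty^2\|f_\theta\|_2^2=O(M^3R^{n+2}).\]
Decoupling \eqref{decoupling} gives
\[\|f\|_4^4\lesssim(AR)^{\frac{n-2}2}(AR)^nM^3R^{n+2}=A^{3n-1}R^{n+1},\]
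and we divide by $A^{4n}$.

Finally, the frequencies of $F$ have size $O(A)$. Hence $\sup_{B_k}|F|^4$ is bounded by $O(A^{n+2})$ times the integral of $|F|^4$ against a rapidly decreasing weight adapted to $B_k$. Summing over $k$ and using the first bound for all centres $\xi_0$ gives \eqref{sups}.
\end{proof}

Let $\nu_V$ be the image of $\mu_V^{\otimes4}$ under $(p_1,\dots,p_4)\mapsto p_1+p_2-p_3-p_4$, so that $\wh\nu_V=|\wh\mu_V|^4$. Let $f_V$ be the convolution of $\nu_V$ with the normalized indicator function of $B(0,1/A)$, and put
\[H_V=2V-2V+B(0,1/A).\]
This is a symmetric open set. By \eqref{maj1} and Lemma \ref{moments},
\begin{equation}\label{density}
f_V\lesssim1,\qquad \int f_V=\|V\|^4,\qquad f_V=0\text{ a.e.\ outside }H_V .
\end{equation}

The next lemma says that adding a small dilate of $\nu_V$ spreads it out much further. Set
\[\omega(u)=\max\big(u,(uA^2)^{-1}\big).\]

\begin{lem}\label{dilates}
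Let $A^{-2}\leq u\leq1$. The image of $\nu_V\otimes\nu_V$ under $(x,x')\mapsto x+ux'$ gives mass $\lesssim A^{-n-2}\omega(u)^{n-1}$ to each ball of radius $1/A$.
\end{lem}
\begin{proof}
By \eqref{maj1} it suffices to bound $\int_{|\xi|\leq A}|\wh\mu_V(\xi)|^4|\wh\mu_V(u\xi)|^4d\xi$. Cover the domain by balls of radius $1/(uA)$. On each of them integrate the first factor and take the supremum of the second. Lemma \ref{moments} gives the bound $\Phi(1/(uA))\,A^{n+2}\Phi(uA)$. This is at most $u^{n-1}$ if $u\geq1/A$, and equals $(uA^2)^{1-n}$ if $u<1/A$.
\end{proof}

\subsection{A single frequency}
For $\alpha>0$ let
\[\mc B_\alpha(V,W)=\sup_{a,b}\Big|\iint a(p)b(q)e(\alpha\,p\cdot q)\,d\mu_V\,d\mu_W\Big|,\]
the supremum being over all weights. It is monotone and subadditive in $V$ and in $W$, and is at most $\|V\|\,\|W\|$. Apply H\"older's inequality in $p$, expand $|\wh{b\mu_W}(\alpha p)|^4$, and integrate in $p$ first. This gives
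\begin{equation}\label{holder}
\mc B_\alpha(V,W)^4\leq O(1)\int|\wh\mu_V(\alpha y)|\,d\nu_W(y).
\end{equation}

We also need a smoothed form of \eqref{holder} for $\alpha\asymp\la$. Let $\chi$ be the normalized indicator function of $B(0,c/(LA))$, where $c>0$ is so small that $\wh\chi(\alpha p)\in[1/2,1]$ on $V$. With the weight $a(p)=1/(2\wh\chi(\alpha p))$ we have $\wh\mu_V(\alpha y)=2\int\wh{a\mu_V}(\alpha(y+y'))\chi(y')\,dy'$. Hence, with $g=\nu_W*\chi$,
\begin{equation}\label{holder2}
\mc B_\alpha(V,W)^4\leq O(1)\int_{H_W}|\wh{a\mu_V}(\alpha y)|\,g(y)\,dy,\qquad \int g=O(1),\quad g\lesssim L^{n+2}.
\end{equation}

Define the \emph{energy} of $V$ by
\[\mc E(V)=\sup_{\rho:V\to[1,2]}A^{n+2}\,\mu_{\rho V}^{\otimes8}\{|p_1+\dots+p_4-p_5-\dots-p_8|\leq1/A\}.\]
It is monotone in $V$. By \eqref{density} we have $\mc E(V)\lesssim1$, and $\mc E(V)\geq A^{-8n}$ if $V$ is nonempty.

\begin{lem}\label{single}
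Let $V,W$ be admissible.
\begin{enumerate}
\item[(i)] If $A^{-2}\leq\alpha\leq1$, then $\mc B_\alpha(V,W)\lesssim\omega(\alpha)^{(n-2)/16}$.
\item[(ii)] If $\alpha\asymp\la$ and $\rho,\rho'$ are rescalings, then
\[\mc B_\alpha(\rho V,\rho'W)\lesssim\big(L^{2n+4}\min(\mc E(V),\mc E(W))\big)^{1/32}.\]
\end{enumerate}
\end{lem}
\begin{proof}
(i) By \eqref{holder}, $\mc B_\alpha^{16}\lesssim\int|\wh\mu_V(\alpha y)|^4d\nu_W(y)$. Cover the support of $\nu_W$ by balls of radius $1/(\alpha A)$. By \eqref{maj1} and Lemma \ref{moments}, each has $\nu_W$-mass $\lesssim(\alpha A)^{-n-2}\Phi(\alpha A)$. Then \eqref{sups} gives $\mc B_\alpha^{16}\lesssim\alpha^{-n-2}\Phi(\alpha A)^2$. This equals $\alpha^n$ if $\alpha\geq1/A$, and $(\alpha A^2)^{2-n}$ otherwise.

(ii) By symmetry it suffices to prove the bound with $\mc E(V)$. Splitting $V$ into $O(1)$ parts and absorbing a power of $2$ into $\alpha$, we may assume that $\rho$ takes values in $[1,2]$. By \eqref{holder2} and H\"older's inequality,
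\[\mc B_\alpha^{32}\lesssim L^{n+2}\int_{|y|\leq O(A)}|\wh{a\mu_{\rho V}}(\alpha y)|^8dy .\]
Substitute $\xi=\alpha y$ and cover the new domain by balls of radius $A$. By \eqref{maj2}, the integral is $O(L^{n+2}\mc E(V))$.
\end{proof}

\section{Additive structure of families of large energy}
In this section and the next we fix $\eps>0$ and assume that $A$ is large in terms of $\eps$, $n$ and the fixed data. Each of the finitely many factors hidden in the symbols $\lesssim$ and $O(\cdot)$ below is then at most $A^\eps$. The parameter $J$ always satisfies $J\geq A^\eps$, so that such factors can be absorbed into powers of $J$.

An admissible family $S$ is called a \emph{$J$-class} if
\[\|S\|\geq1/J\qquad\text{and}\qquad|6H_S|\leq J .\]
For comparison, the $1/A$-neighbourhood of $\zz^{n+2}\cap B(0,A)$ has measure $\asymp1$.

\begin{lem}\label{bsg}
If $\mc E(V)\geq\theta$, with $0<\theta\leq1$, then for some rescaling $\rho:V\to[1,2]$ the family $\rho V$ contains an $(A^\eps/\theta)^C$-class.
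\end{lem}
\begin{proof}
Put $K=A^\eps/\theta$ and $N=A^{n+2}$. Choose $\rho$ which attains half the supremum in $\mc E(V)$. Move each point of $\rho V$ to a nearest point of $Z=A^{-1}\zz^{n+2}$. Let $\mu'$ be the resulting measure and $f=\mu'*\mu'$, regarded as functions on $Z$. By \eqref{density} and the choice of $\rho$,
\[\|f\|_{\ell^1}=O(1),\qquad\|f\|_{\ell^2}^2\lesssim N^{-1},\qquad\theta N^{-1}=O(\|f*f\|_{\ell^2}^2).\]
Write $f=f_1+f_2+f_3$ according as $Nf<K^{-2}$, $K^{-2}\leq Nf\leq K^2$ or $Nf>K^2$. Then $\|f_1\|_{\ell^2}\lesssim K^{-1}N^{-1/2}$ and $\|f_3\|_{\ell^1}\lesssim K^{-2}$. By Young's inequality, $\|f_2*f_2\|_{\ell^2}\geq\frac12\|f*f\|_{\ell^2}$.

The support $F$ of $f_2$ therefore has at most $K^3N$ elements and at least $K^{-C}N^3$ additive quadruples. By (A2) in the appendix, there is $F'\subset F$ with $\sharp F'\geq K^{-C}N$ and $\sharp(12F'-12F')\leq K^CN$. Since $\sum_{F'}f\geq K^{-C}$, some translate of $F'$ has $\mu'$-mass at least $K^{-C}$. Let $S$ consist of the points of $\rho V$ which were moved into this translate. Then $\|S\|\geq K^{-C}$. Moreover $6H_S\subset12F'-12F'+B(0,O(1/A))$, so $|6H_S|\leq K^C$.
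\end{proof}

For bounded open sets $Y,Y'$, let $[Y:Y']$ be the least number of translates of $Y'$ which cover $Y$. It is unchanged when both sets are dilated by the same factor, and $[Y:Y'']\leq[Y:Y'][Y':Y'']$. We call $Y$ and $Y'$ \emph{$\Lambda$-commensurable} if $[Y:Y']\leq\Lambda$ and $[Y':Y]\leq\Lambda$. For a class $S$ we put $G_S=2H_S$.

\subsection{A class is commensurable with few of its dilates}

\begin{lem}\label{gap}
Let $S$ be a $J$-class, let $\Lambda\geq J$, and let $I_0\subset(0,\infty)$ be a fixed compact interval. The set of $u\in I_0$ with $[u\cdot G_S:G_S]\leq\Lambda$ is contained in a finite union of intervals of total length $O(\Lambda^{C/n}A^{-2})$.
\end{lem}
\begin{proof}
Write $G=G_S$. Let $u_1,u_2$ belong to this set, and suppose that $u=|u_1-u_2|$ lies in $[A^{-2},1]$. Since $u\cdot G\subset u_1\cdot G-u_2\cdot G$, the set $G+u\cdot G$ is covered by $\Lambda^2$ translates of $3G=6H_S$. Its measure is therefore at most $\Lambda^3$.

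On the other hand, convolve the measure of Lemma \ref{dilates} with the normalized indicator function of $B(0,1/A)$. The result has mass at least $J^{-8}$, is carried by $G+u\cdot G$, and has density $\lesssim\omega(u)^{n-1}$. Hence $\omega(u)\geq1/D$, where $D=\Lambda^{C/n}$.

It follows that any two points of the set satisfy $|u_1-u_2|\geq1/D$ or $|u_1-u_2|\leq DA^{-2}$. Divide $I_0$ into $O(D)$ intervals of length less than $1/D$. The part of the set in each of them has diameter at most $DA^{-2}$.
\end{proof}

\subsection{Classes which interact with a common class}
From now on we also assume that $J\geq L^{n+2}$.

\begin{lem}\label{link}
Let $S,S',U$ be $J$-classes, let $K\geq J$, and let $\alpha,\alpha'\asymp\la$. If $\mc B_\alpha(S,U)\geq1/K$ and $\mc B_{\alpha'}(S',U)\geq1/K$, then $\alpha\cdot G_S$ and $\alpha'\cdot G_{S'}$ are $K^C$-commensurable.
\end{lem}
\begin{proof}
By \eqref{holder2} there is a weight $a$ such that
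\[Y=\{y\in H_U;\ |\wh{a\mu_S}(\alpha y)|\geq K^{-6}\}\]
has measure at least $K^{-C}$. Define $a'$ and $Y'$ in the same way from $S'$ and $\alpha'$. The function $x\mapsto|Y\cap(Y'+x)|$ has integral $|Y||Y'|$ and vanishes outside $2H_U$, a set of measure at most $J$. So $|Y\cap(Y'+x)|\geq K^{-C}$ for some $x$. Multiplying $a'(p)$ by $e(-\alpha'x\cdot p)$, we obtain
\[\int_{|y|\leq O(A)}|\wh{a\mu_S}(\alpha y)|^4\,|\wh{a'\mu_{S'}}(\alpha'y)|^4dy\geq K^{-C}.\]

Put $u=\alpha'/\alpha\asymp1$ and $\xi=\alpha y$, and cover the new domain by balls of radius $A$. These two operations cost a factor $O(L^{n+2})\leq K^2$. Then \eqref{maj2} gives
\[A^{n+2}(\nu_S\otimes\nu_{S'})\{|x-ux'|\leq1/A\}\geq K^{-C}.\]
If $|x-ux'|\leq1/A$, the balls $B(x,1/A)$ and $B(ux',u/A)$ meet in a set of measure $\asymp A^{-n-2}$. Hence $\int f_S(x)f_{S'}(x/u)\,dx\geq K^{-C}$. By \eqref{density}, the set $Z=H_S\cap u\cdot H_{S'}$ has measure at least $K^{-C}$.

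Now $|G_S+Z|\leq J$ and $|u\cdot G_{S'}+Z|=O(J)$. By the covering lemma (A3), each of $G_S$ and $u\cdot G_{S'}$ is covered by $K^C$ translates of $Z-Z$. Since $Z-Z\subset G_S\cap u\cdot G_{S'}$, the lemma follows.
\end{proof}

\begin{cor}\label{few}
Let $S,U$ be $J$-classes, let $I=\la\cdot I_0$ with $I_0\subset(0,\infty)$ a fixed compact interval, and let $0<\eta\leq1$. Then
\[A^2\,|\{\alpha\in I;\ \mc B_\alpha(S,U)\geq\eta\}|\lesssim(J/\eta)^{C/n}.\]
If $n$ is larger than an absolute constant, then also
\[A^2\int_I\min(\mc B_\alpha(S,U),\eta)\,d\alpha\lesssim J^{C/n}\eta^{1/2}.\]
\end{cor}
\begin{proof}
Fix one element $\alpha_1$ of the set. For any other element $\alpha$, Lemma \ref{link} with $S'=S$ gives $[(\alpha/\alpha_1)\cdot G_S:G_S]\leq(J/\eta)^C$. Apply Lemma \ref{gap}, and note that $\la\leq J^{1/n}$. The second bound follows by summing the first over the levels $2^{-k}\eta$, provided that $C/n\leq1/2$.
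\end{proof}

\section{Proof of the bilinear estimate}
We may assume that $A$ is large, the theorem being trivial otherwise. Since $\tau=O(1)$, we may replace $\tau$ by $\min(\tau,1)$.

\subsection{Decomposition by energy}
Apply Lemma \ref{bsg} with $\theta=1/2$ repeatedly, each time removing from $V$ the subfamily that it provides, until what is left has energy less than $1/2$. Continue with $\theta=1/4$, $1/8$, and so on. After $O(\log A)$ stages nothing is left. We obtain a partition $V=\bigcup_jV_j$ with two properties:
\begin{itemize}
\item $\mc E(V_j)\lesssim2^{-j}$;
\item a rescaling of $V_j$, with values in $[1,2]$, is a disjoint union of $(2^jA^\eps)^C$-classes.
\end{itemize}
Decompose $W=\bigcup_kW_k$ in the same way. It suffices to bound the part of $\mc T$ coming from one pair $(V_j,W_k)$. Put
\[\theta=\min(2^{-j},2^{-k}),\qquad J=\big(A^\eps L^{n+2}/(\theta\tau)\big)^{C},\]
with $C\geq 1$ so large that all these classes are $J$-classes.

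Let $\kappa$ be the supremum of $\mc B_\alpha(\rho V_j,\rho'W_k)$ over all $\alpha\asymp\la$ and all rescalings $\rho,\rho'$, with fixed bounds large enough for the uses below. For $A^{-4/3}\leq\la\leq1$ we have $\omega(\la)\leq\la^{1/2}$. Thus Lemma \ref{single}, together with the trivial bound when $\la\geq1$, gives
\begin{equation}\label{kappa}
\kappa\lesssim\min\big((L^{2n+4}\theta)^{1/32},\ \la^{(n-2)/32}\big).
\end{equation}

The form \eqref{form} is essentially invariant under rescaling. Indeed, substitute $\alpha=\rho(p)\rho'(q)\beta$. The phase becomes $e(\beta\,\rho(p)p\cdot\rho'(q)q)$, and the factor $(\rho(p)\rho'(q))^{1+it}$ goes into the weights. By Mellin inversion,
\begin{equation}\label{mellin}
\psi\big(\rho(p)\rho'(q)\beta/\la\big)=\psi_1(\beta/\la)\int_\rr\tilde\psi(v)\,\rho(p)^{iv}\rho'(q)^{iv}(\beta/\la)^{iv}dv,
\end{equation}
where $\tilde\psi$ is integrable and $\psi_1$ is a wider cutoff. So $\mc T$ is an integrable superposition of forms of the same type on the rescaled families.

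We may therefore assume that $V_j=\bigcup_iS_i$ and $W_k=\bigcup_lU_l$ are disjoint unions of $J$-classes. There are $O(J)$ classes on each side.

\subsection{Active frequencies}
Let $I=\la\cdot I_0$ be a compact interval containing the support of $\psi(\cdot/\la)$, and put
\[E_{il}=\{\alpha\in I;\ \mc B_\alpha(S_i,U_l)\geq J^{-8}\}.\]
We say that $S_i$ and $U_l$ are \emph{adjacent} if $E_{il}\neq\emptyset$. By Corollary \ref{few}, for $n$ large,
\begin{equation}\label{inactive}
A^2|E_{il}|\lesssim J^{C/n},\qquad\sum_{i,l}A^2\int_{I\setminus E_{il}}\mc B_\alpha(S_i,U_l)\,d\alpha\lesssim J^{-1}.
\end{equation}
Consequently, the contribution to $\mc T$ of any collection $\mc S$ of classes $S_i$ is
\begin{equation}\label{area}
\lesssim J^{C/n}\sum_{\substack{S_i\in\mc S\\ U_l\text{ adjacent to }S_i}}\|S_i\|\,\|U_l\|\ +\ J^{-1}.
\end{equation}
In particular the total contribution of $(V_j,W_k)$ is $\lesssim J^{C/n}\tau+J^{-1}$.

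\subsection{Merging the classes}
Let $K\geq1$. Suppose that, for some $U_*$ among the $U_l$, the classes $S_i$ adjacent to $U_*$ have total mass at least $1/K$. Remove these classes and call them a \emph{cluster}. Repeat with the remaining $S_i$ for as long as possible. This produces $O(K)$ clusters. By \eqref{area}, the classes which are never removed contribute $\lesssim J^{C/n}K^{-1}+J^{-1}$.

Fix a cluster $\mc S$, with its class $U_*$, and write $G_i=G_{S_i}$. For each $S_i\in\mc S$ choose a frequency $\la\sigma_i\in E_{i*}$. Fix one $S_{i_0}\in\mc S$ and let $G=\sigma_{i_0}\cdot G_{i_0}$. By Lemma \ref{link},
\begin{equation}\label{common}
\sigma_i\cdot G_i\text{ is $J^C$-commensurable with }G\text{ for every }S_i\in\mc S.
\end{equation}
For each $U_l$ which is adjacent to some member $S_{i(l)}$ of $\mc S$, choose $\sigma_l'$ such that $\la\sigma_{i(l)}\sigma_l'\in E_{i(l),l}$. For the other $l$ put $\sigma_l'=1$. All the numbers $\sigma_i,\sigma'_l$ are $\asymp1$.

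Now let $S_i\in\mc S$ and $\alpha\in E_{il}$, and write $\alpha=\la\sigma_i\sigma_l'u$. Lemma \ref{link}, applied to $S_i$, $S_{i(l)}$ and $U_l$, shows that $(u\sigma_i)\cdot G_i$ and $\sigma_{i(l)}\cdot G_{i(l)}$ are $J^C$-commensurable. By \eqref{common} it follows that $[u\cdot G:G]\leq J^C$. By Lemma \ref{gap}, $u$ therefore lies in a finite union of intervals $\mc U$ with
\[A^2|\mc U|\lesssim J^{C/n},\]
and $\mc U$ \emph{does not depend on $i$ or $l$}.

In the part of $\mc T$ coming from $S_i\times U_l$, substitute $\alpha=\la\sigma_i\sigma_l'u$, and split the integral according as $u\in\mc U$ or not. The terms with $u\notin\mc U$ have $\alpha\notin E_{il}$. By \eqref{inactive}, their sum over all clusters is $\lesssim J^{-1}$.

For $u\in\mc U$ we first sum over $S_i\in\mc S$ and over $l$. The phase is $e(\la u\,\sigma_ip\cdot\sigma_l'q)$, and the cutoff $\psi(\sigma_i\sigma'_lu)$ can be separated as in \eqref{mellin}. The numbers $\sigma_i$ and $\sigma_l'$ define rescalings of the union of the cluster and of $W_k$. So these terms contribute
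\[\lesssim\la A^2|\mc U|\,\kappa\lesssim J^{C/n}\kappa .\]

Altogether, the contribution of $(V_j,W_k)$ is $\lesssim J^{C/n}(K\kappa+K^{-1})+J^{-1}$. Choose $K=\max(1,\kappa^{-1/2})$, and recall that $\kappa=O(1)$. Combined with \eqref{area}, this bounds the contribution by
\begin{equation}\label{final}
J^{C/n}\min(\tau,\kappa^{1/2})+J^{-1}.
\end{equation}

\subsection{Conclusion}
We have $J^{-1}\leq\tau L^{-n-2}\leq\min(\tau,\la^{n/100})$ and $J^{C/n}\leq A^{C\eps}L^C(\theta\tau)^{-C/n}$. Put $\theta_0=(\tau L^{-n-2})^{300}$.

If $\theta\geq\theta_0$, then $J^{C/n}\leq A^{C\eps}L^C\tau^{-C/n}$. We bound $\kappa^{1/2}$ by the second term in \eqref{kappa} when $\la\leq1$, noting that $(n-2)/64\geq n/100$.

If $\theta<\theta_0$, we use the first term in \eqref{kappa}. For $n$ larger than an absolute constant,
\[\theta^{-C/n}\kappa^{1/2}\lesssim\theta^{1/100}L^{(n+2)/32}\leq\tau L^{-n-2}.\]

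In both cases \eqref{final} is $\lesssim A^{C\eps}L^C\tau^{-C/n}\min(\tau,\la^{n/100})$. Since $\eps$ is arbitrary, Theorem \ref{bilinear} is proved. \qed

\section{Growth of the Poincar\'e series}
Write $s=\sigma+it$ and $d_\gamma=d(m,\gamma m')$. By conjugation we may assume that $t$ is positive, and we take it large. Fix $\chi\in C_0^\infty((-1,1))$ with $\chi\geq0$ and $\sum_{j\in\zz}\chi(r-j)=1$, and put
\[S_j(s)=\sum_{\gamma\in\Gamma}\chi(d_\gamma-j)e^{-sd_\gamma},\qquad j\geq0 .\]
By the definition of $\delta$ we have the trivial bound
\begin{equation}\label{trivial}
S_j(s)=O(e^{(\delta-\sigma+\eps)j}).
\end{equation}

\subsection{Distant orbit points}
These are handled by spectral theory.

\begin{lem}\label{tail}
Let $j_0=\lfloor3\log t\rfloor$. Locally uniformly in $\sigma>n/2$,
\[P_s(m,m')=\sum_{j\leq j_0}S_j(s)+O\big(1+t^{\,n+1+3(\frac n2-\sigma)}\log t\big).\]
\end{lem}
\begin{proof}
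Let $k_j(r)=\chi(r-j)e^{-sr}$ and let $\varphi_z$ be the spherical function on $\hh^{n+1}$ with eigenvalue $z(n-z)$. Then $S_j(s)$ is the value at $(m,m')$ of the kernel of $h_j(\Delta_X)$, where
\[h_j(z(n-z))={\rm vol}(S^n)\int_0^\infty k_j(r)\varphi_z(r)\sinh^nr\,dr .\]
The spectrum of $\Delta_X$ below $n^2/4$ consists of finitely many eigenvalues $s_i(n-s_i)$, with $n/2<s_i\leq n$; see \cite{LP,GM}.

For $z=n/2+i\zeta$ with $\zeta$ real, $\varphi_z(r)=O((1+r)e^{-nr/2})$. Applying powers of the Laplacian to $k_j$ gives, for $j\geq2$ and every $M$,
\[h_j(z(n-z))=O\big(je^{(\frac n2-\sigma)j}(1+|\zeta|/t)^{-M}\big).\]
The spectral projector of $[0,\Lambda^2]$ has kernel $O(\Lambda^{n+1})$ at $(m,m)$ and at $(m',m')$, by the short time heat kernel bound. By Cauchy--Schwarz, the spectrum in $[n^2/4,\infty)$ contributes $O(je^{(n/2-\sigma)j}t^{n+1})$ to $S_j(s)$. The sum of these contributions over $j>j_0$ is holomorphic in ${\rm Re}(s)>n/2$ and obeys the stated bound.

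Put $\vartheta(r)=\sum_{j\geq1}\chi(r-j)$. When ${\rm Re}(s)>n$, the eigenvalue $s_i(n-s_i)$ contributes to $\sum_{j>j_0}S_j(s)$ a constant multiple of
\[\int\vartheta(r-j_0)e^{-sr}\varphi_{s_i}(r)\sinh^nr\,dr .\]
For $r\geq1$, the function $\varphi_{s_i}(r)\sinh^nr$ is a finite linear combination of exponentials $e^{ar}$ with $a\leq n$ real, up to $O(e^{nr/2})$. The remainder gives a holomorphic function which is $O(1)$ for $\sigma>n/2$. Each exponential gives
\[\frac{e^{(a-s)j_0}}{s-a}\int\vartheta'(r)e^{(a-s)r}dr .\]
This is meromorphic in $s$, and is $O(1)$ because the last integral decreases faster than any power of $t$. The lemma follows by uniqueness of the continuation.
\end{proof}

The proof shows that the poles of $P_s$ in ${\rm Re}(s)>n/2$ are real. The lemma and \eqref{trivial} show that $P_s$ grows polynomially there. By the Phragm\'en--Lindel\"of principle, $\mu$ is convex and nonincreasing on $(n/2,\infty)$.

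\subsection{Cutting at the midpoint}
Let $C_0$ and $n_0$ be as in Theorem \ref{bilinear}. We may assume that $n_0\geq800C_0$.

\begin{prop}\label{middle}
Let $\frac12\log t\leq j\leq3\log t$, $\la=te^{-j}$ and $L=\max(\la,1/\la)$. For $0\leq v\leq1/2$ and $\eps>0$,
\[S_j(s)=O\Big(t^{-\frac12+\eps}\,L^{C_0}\,\la^{vn/100}\,e^{j(\delta-\sigma+w)}\Big),\qquad w=(n-\delta)\Big(v+\frac{C_0}n\Big).\]
\end{prop}
\begin{proof}
Put $A=e^{j/2}$, so that $A^{-4/3}\leq\la\leq A^2$. We work in the hyperboloid model, where $\ell=\cosh d(p,q)=-\langle p,q\rangle$ for the Lorentz form. Since $\ell e^{-d}=\frac12(1+e^{-2d})$ and $te^{-2j}\leq1$, we can write
\[\chi(d-j)e^{-sd}=e^{-\sigma j}g(\ell/A^2)\,\ell^{-it},\]
with $g$ in a bounded subset of $C_0^\infty((0,\infty))$.

For $\ell\asymp A^2$, choose $\psi$ equal to $1$ on a sufficiently long interval. Substituting $\alpha=x/\ell$ and using stationary phase at $x=t/2\pi$, we get
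\begin{equation}\label{phase}
A^2\int\psi(\alpha/\la)\alpha^{it}e(-\alpha\ell)\,d\alpha=c(t)\,A^2\ell^{-1-it}+O(t^{-\infty}),\qquad|c(t)|\asymp t^{1/2},
\end{equation}
with $c(t)$ independent of $\ell$. The error term is harmless, since $A^2\leq t^3$.

Let $f$ be a smooth function supported in $[0,1)$, constant near $0$, with $\int_{\hh^{n+1}}f(d(y,y'))\,dy=1$. Write ${\rm mid}(p,q)$ for the midpoint of the segment from $p$ to $q$, and let $\mc F$ be a fundamental domain for $\Gamma$. Unfolding gives
\[S_j(s)=e^{-\sigma j}\int_{\mc F}\ \sum_{p\in\Gamma m,\ q\in\Gamma m'}f\big(d(y,{\rm mid}(p,q))\big)\,g(\ell/A^2)\,\ell^{-it}\,dy .\]
The integrand vanishes unless $y$ is within a bounded distance of the convex hull of the limit set. By geometric finiteness, the set $\mc F'$ of such $y\in\mc F$ has finite volume \cite{Bow}.

Fix $y\in\mc F'$ and move it to $(1,0,\dots,0)$ by an isometry. Then
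\[\cosh d(y,{\rm mid}(p,q))=\frac{p_0+q_0}{\sqrt{2+2\ell}},\]
and $p_0,q_0\asymp A$ on the support of the summand. The amplitude $f\,g\,\ell/A^2$ is therefore the restriction of a function of $(p/A,q/A)$ which lies in a bounded subset of $C_0^\infty(\rr^{2n+4})$. Use a partition of unity to split it into $O(1)$ pieces, each supported in a product of two small cubes on which $p_0,q_0\asymp A$ and $\ell\asymp A^2$. Expand each piece in a Fourier series. This separates the variables $p$ and $q$, with coefficients that are summable uniformly in all the parameters.

For one such product, let $V_y$ consist of the points $p\in\Gamma m$ in the first cube. Let $W_y$ consist of the vectors $(-q_0,q')$ with $q\in\Gamma m'$ in the second cube. The Euclidean product of these two vectors is $-\ell$.

Both families are admissible, uniformly in $y$. Indeed $p_0-|p'|=1/(p_0+|p'|)$. Points with $p_0\asymp A$ whose directions agree to within $1/A$ are at bounded hyperbolic distance from each other, and an orbit is uniformly discrete.

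By \eqref{phase} and Theorem \ref{bilinear}, with $\tau_y=\|V_y\|\,\|W_y\|$, the contribution of this product to the integrand is
\[\lesssim t^{-1/2}A^{2n}L^{C_0}\,\tau_y^{1-v-C_0/n}\la^{vn/100}.\]
Here we used $\min(\tau,\la^{n/100})\leq\tau^{1-v}\la^{vn/100}$.

A pair $(p,q)$ counted in $\tau_y$ satisfies $d(p,q)=j+O(1)$, and $d(y,p)$ and $d(y,q)$ are both $j/2+O(1)$. So its midpoint is within $O(1)$ of $y$. Unfolding again, we find
\[\int_{\mc F'}\tau_y\,dy=O\big(A^{-2n}\,\sharp\{\gamma;\ d_\gamma\leq j+O(1)\}\big)\lesssim e^{j(\delta-n)}.\]
Since $\mc F'$ has finite volume and $0<1-v-C_0/n<1$, H\"older's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Put $u=\delta-\sigma$, so that $C_0\leq u\leq n/800$ and $\sigma\geq n-n/400$. The remainder in Lemma \ref{tail} is then $O(1)$. By \eqref{trivial}, the terms with $j<\frac12\log t$ contribute $O(t^{u/2+\eps})$, and $u/2\leq u-1/2$.

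For the $O(\log t)$ remaining values of $j$ we have $e^j=t/\la$, and Proposition \ref{middle} gives
\[S_j(s)=O\big(t^{u+w-\frac12+\eps}\,L^{C_0}\la^{vn/100-u-w}\big).\]
If $\la\geq1$, take $v=0$. The total power of $\la$ is $C_0-u-w\leq0$, and $w\leq u(n-\delta)/n$.

If $\la\leq1$, take $v=400u/n\leq1/2$. Then $w\leq401u(n-\delta)/n\leq u$, and the total power of $\la$ is $4u-u-w-C_0\geq0$.

In both cases $S_j(s)=O(t^{u-\frac12+401u(n-\delta)/n+\eps})$.
\end{proof}

\subsection{The resolvent}
\begin{proof}[Proof of Corollary \ref{cor1}]
The resolvent kernel of $\hh^{n+1}$ at distance $d>0$ is
\[\frac{\Gamma(s)}{2\pi^{n/2}\,\Gamma(s-\frac n2+1)}\sum_{k\geq0}a_k(s)\,e^{-(s+2k)d},\qquad a_k(s)=\frac{(n/2)_k\,(s)_k}{k!\,(s-\frac n2+1)_k}.\]
For fixed $\sigma>n/2$, the prefactor is $O(t^{n/2-1})$, and $a_k(s)$ grows at most polynomially in $k$, uniformly in $t$. Summing over $\Gamma$ and continuing in $s$ expresses $R_X(s;m,m')$ as the prefactor times $\sum_ka_k(s)P_{s+2k}(m,m')$. The terms with $\sigma+2k>n+1$ have a bounded sum, because $\inf_\gamma d_\gamma>0$. Each of the others is $O(t^{\mu(\sigma)+\eps})$, because $\mu$ is nonincreasing.
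\end{proof}

\subsection{Integral groups}
\begin{proof}[Proof of Proposition \ref{sharp}]
Suppose that $P_{\sigma+it}=O(|t|^\mu)$ for $|t|\geq1$, with $\mu\geq0$. Let $T=C_1e^j$, where $C_1$ is a large constant, and let $T\leq t\leq2T$. With $\tilde\chi(z)=\int\chi(r)e^{zr}dr$,
\[S_j(s)=\frac1{2\pi i}\int_{{\rm Re}(z)=n+1}P_{s+z}\,e^{jz}\tilde\chi(z)\,dz .\]
Move the contour to ${\rm Re}(z)=0$, apart from a bounded detour which stays to the right of the poles, where $|{\rm Im}(z)+t|\leq1$. On the detour $\tilde\chi(z)=O(T^{-\infty})$. We conclude that $S_j(s)=O(T^\mu)$.

On the other hand, $\cosh d_\gamma$ is an integer. So the distinct values of $d_\gamma$ in $(j-1,j+1)$ are $O(e^j)$ in number, and are separated by at least a constant times $e^{-j}$. Let $r(d)$ be the number of $\gamma$ with $d_\gamma=d$. For $C_1$ large, the mean value theorem for exponential sums \cite{MV} gives
\[\frac1T\int_T^{2T}|S_j(\sigma+it)|^2dt\geq\frac12\sum_dr(d)^2\chi(d-j)^2e^{-2\sigma d}.\]
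The counting asymptotics of \cite{LP,GM} give $\sum_dr(d)\chi(d-j)\asymp e^{\delta j}$. By Cauchy--Schwarz, the right side above is at least a constant times $e^{(2\delta-1-2\sigma)j}$. Hence $\mu\geq\delta-\sigma-1/2$.
\end{proof}

\section{Distances in Euclidean space}
\begin{proof}[Proof of Corollary \ref{cor2}]
We may assume that $E\subset B(0,A)$ and $r\leq3A$. To $x,y\in E$ we attach the vectors
\[p=\big(A,\ x,\ |x|^2/A\big),\qquad q=\big((|y|^2-r^2)/A,\ -2y,\ A\big)\]
in $\rr^{n+2}$, so that $p\cdot q=|x-y|^2-r^2$. The vectors $p$ lie on a fixed linear image of the light cone, and their directions are separated by a constant times $1/A$. So they form an admissible family $V$. The vectors $q$ are their images under a linear map with bounded norm and bounded inverse, so they form an admissible family $W$.

Let $\phi\geq0$ be an even Schwartz function on $\rr$, with $\phi\geq1$ on $[-1,1]$ and with $\wh\phi$ supported in $[-1,1]$. The number of pairs to be counted is at most
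\[2A^{2n}\,{\rm Re}\int_0^1\wh\phi(\alpha)\iint e(\alpha\,p\cdot q)\,d\mu_V\,d\mu_W\,d\alpha .\]
By Lemma \ref{single}(i), the range $\alpha=O(A^{-4/3})$ contributes
\[\lesssim A^{2n}\Big(A^{-2}+\int_{A^{-2}}^{\infty}(\alpha A^2)^{-\frac{n-2}{16}}d\alpha\Big)\lesssim A^{2n-2}.\]
Split the remaining range smoothly into dyadic pieces $\alpha\asymp\la$, with $A^{-4/3}\leq\la\leq1$, and apply Theorem \ref{bilinear} with $t=0$. Since $\min(\tau,\la^{n/100})\leq\tau^{1/2}\la^{n/200}$, each piece contributes $\lesssim A^{2n-2}\la^{n/200-C_0}\leq A^{2n-2}$.
\end{proof}

\appendix
\section{Decoupling and sumset inequalities}
\noindent(A1) \emph{Decoupling for the cone} \cite[Theorem 1.2]{BD}. Let $n\geq2$. Cover the $\eta$-neighbourhood of a fixed truncated light cone in $\rr^{n+2}$ by boundedly overlapping sectors $\theta$ of aperture $\asymp\eta^{1/2}$. If $\wh f_\theta$ is supported in $\theta$, then for every $\eps>0$,
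\begin{equation}\label{decoupling}
\Big\|\sum_\theta f_\theta\Big\|_{L^4}^4\leq C_{n,\eps}\,\eta^{-\frac{n-2}2-\eps}\Big(\sum_\theta\|f_\theta\|_{L^4}^2\Big)^2 .
\end{equation}
This is the case $p=4$ of the theorem, which lies above or at the critical exponent $2(n+2)/n$.

\medskip
\noindent(A2) \emph{Balog--Szemer\'edi--Gowers and Pl\"unnecke--Ruzsa} \cite[\S2.5 and \S6.5]{TV}. Let $F$ be a finite subset of an abelian group and let $K\geq2$. Suppose that $x_1+x_2=x_3+x_4$ has at least $(\sharp F)^3/K$ solutions in $F$. Then there is $F'\subset F$ with $\sharp F'\geq K^{-C}\sharp F$ and $\sharp(kF'-kF')\leq K^{Ck}\sharp F$ for all $k\geq1$. The constant $C$ is absolute.

\medskip
\noindent(A3) \emph{Ruzsa's covering lemma.} If $Y,Z\subset\rr^{n+2}$ are bounded, open and nonempty, then $[Y:Z-Z]\leq|Y+Z|/|Z|$. To see this, take a maximal family of disjoint translates $y+Z$ with $y\in Y$.

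\end{document}
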